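\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\bm}{\mathbf m}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Coulomb gases with charges of both signs]{Charges of both signs: uniform log-Sobolev inequality and exact spectral gap for the two-dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove functional inequalities, with constants independent of the number $N$ of particles, for two-dimensional Coulomb gases in which attraction and repulsion are both present and neither is regularized. The first result concerns the mean-field regime, that is, the Gibbs ensemble of point vortices. On every closed surface, at every positive temperature and for arbitrary bounded charges, this ensemble satisfies a uniform log-Sobolev inequality. At low temperature, no such inequality holds for one particle uniformly in the positions of the others. We overcome this by a virial estimate, which shows that concentrated configurations have Dirichlet energy of order $N$. The second result concerns the two-component plasma at a fixed inverse temperature $\beta$, in the whole stability range $0<\beta<2$. For the neutral plasma on the unit sphere, the spectral gap on symmetric observables is exactly $2-\beta/2$, for every $N$. In the plane with Gaussian confinement, it is exactly the Gaussian gap.
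\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and functional inequalities}

\subsubsection{Basic notation}
Let $M$ be a closed connected Riemannian surface, with distance $d$ and normalized area measure $\sigma$. We write $\|\cdot\|_p$ for the norm of $L^p(\sigma)$. On $M^N$ we use the product metric and the product measure $\bm=\sigma^{\otimes N}$, and we set $r_{ij}=d(z_i,z_j)$. For a probability measure $\mu$ and a real Lipschitz function $f$, let
$$
\EE_\mu[f]=\int|\nabla f|^2d\mu,\qquad \Ent_\mu(f^2)=\mu(f^2\log f^2)-\mu(f^2)\log\mu(f^2).
$$
The relative entropy of a probability measure $Q=f^2\mu$ is $H(Q|\mu)=\Ent_\mu(f^2)$.

\subsubsection{Functional inequalities}
The \emph{log-Sobolev inequality} (LSI) and the \emph{Poincar\'e inequality} read
$$
\Ent_\mu(f^2)\le2C_{\rm LS}\,\EE_\mu[f],\qquad \Var_\mu(f)\le C_P\,\EE_\mu[f].
$$
An LSI is \emph{defective} if a term $D\mu(f^2)$ is added to its right-hand side. A defective LSI and a Poincar\'e inequality together imply an LSI, by Rothaus' inequality \cite{Rot}
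\begin{equation}\label{rothaus}
\Ent_\mu(f^2)\le\Ent_\mu\big((f-\mu(f))^2\big)+2\Var_\mu(f).
\end{equation}

We use two properties of the product measure. First, if $Q_i$ denotes the conditional law of $z_i$ given the other coordinates under $Q$, the tensorization of entropy \cite{Led} states that
\begin{equation}\label{han}
H(Q|\bm)\le\sum_{i=1}^N\int H(Q_i|\sigma)\,dQ .
\end{equation}
Second, by a theorem of Bobkov and Houdr\'e \cite{BH}, there is a constant $C_M$, independent of $N$, such that every Lipschitz function $v$ on $M^N$ satisfies
\begin{equation}\label{cheeger}
\int|v-\bm(v)|\,d\bm\le C_M\int|\nabla v|\,d\bm .
\end{equation}

\subsection{The Coulomb gas with signed charges}
Let $g$ be the Green function of $M$, defined by
$$
-\Delta g(\cdot,z')=2\pi\big(\delta_{z'}-|M|^{-1}\big),\qquad\int g(\cdot,z')\,d\sigma=0 .
$$
It is symmetric and of positive type. In a conformal coordinate $w$, the function $g+\log|w-w'|$ is smooth. In particular, $|g+\log d|\le C$ and $|\nabla g|\le C/d$.

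Given charges $e_1,\dots,e_N\in[-1,1]$ and $\beta\in(0,2)$, we consider
\begin{equation}\label{gibbs}
\mu=\frac1Z\,e^{-U}\bm,\qquad U(z)=\beta\sum_{i<j}e_ie_j\,g(z_i,z_j).
\end{equation}
We have $Z\ge1$ by Jensen's inequality, and $Z<\infty$ by Lemma~\ref{finite}. For $\beta\ge2$, a single pair of opposite unit charges makes $Z$ infinite. Two regimes are classical.
\begin{itemize}
\item[-] In the \emph{mean-field regime}, $\beta=\Gamma/N$ with $\Gamma>0$ fixed. Then $\mu$ is the Gibbs ensemble of point vortices with circulations $e_i$.
\item[-] In the \emph{two-component plasma}, $e_i=\pm1$ and $\beta$ is fixed as $N\to\infty$.
\end{itemize}

The density of $\mu$ is continuous and positive on an open set of full measure, so $\EE_\mu$ is closable. The \emph{Langevin dynamics} is the Markov semigroup associated with its closure. Away from collisions, its generator is $\Delta-\nabla U\cdot\nabla$. The conditional law of the $i$-th particle is
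\begin{equation}\label{cond}
\mu_i=\frac{e^{-\Phi_i}\sigma}{\sigma(e^{-\Phi_i})},\qquad\Phi_i=\beta\sum_{j\ne i}e_ie_j\,g(\cdot,z_j).
\end{equation}

\subsection{Objectives: attraction and repulsion together}
We ask whether the Langevin dynamics relaxes at a rate independent of $N$ when both signs are present.

A standard way to prove such a statement starts from an inequality for $\mu_i$ which is uniform in the positions of the other particles. For signed charges, this starting point is false, even in the mean-field regime. Take $N/2$ unit charges of each sign. Place half of the negative charges within distance $\eta$ of a point $a$, the other half in the same pattern near a point $b$, and the positive charges elsewhere. A positive particle then sees two wells of the form $d^{-\Gamma/4}$. If $\Gamma>8$, its law concentrates on $\{a,b\}$ as $\eta\to0$, with comparable masses at the two points. Its Poincar\'e constant therefore tends to infinity.

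Such clusters are destroyed by their own repulsion, and a proof has to use this collective effect. We do so in two ways.

\emph{Localization.} In the mean-field regime, we integrate by parts along a vector field which is almost conformal. The interaction then contributes a quadratic form in the charges which is nonnegative, up to a small error. It follows that functions supported on concentrated configurations have Dirichlet energy at least $N$ times their mass. This absorbs a defect of order $N$ on those configurations. One-particle log-Sobolev inequalities are needed only on the remaining ones.

\emph{Plurisubharmonicity.} At fixed $\beta$, attraction gives a plurisubharmonic weight. After the extraction of one Vandermonde determinant for each species, so does repulsion. H\"ormander's estimate then applies with no loss in $N$.

\subsection{Main results}

Our first result holds at every positive temperature. It assumes neither neutrality nor any symmetry of the observable.

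\begin{thm}\label{T1}
For every closed connected surface $M$ and every $\Gamma>0$, there are constants $N_0$ and $C_{\rm LS}$, depending only on $M$ and $\Gamma$, with the following property. For all $N\ge N_0$ and all charges $e\in[-1,1]^N$, the measure \eqref{gibbs} with $\beta=\Gamma/N$ satisfies
$$
\Ent_\mu(f^2)\le2C_{\rm LS}\int_{M^N}|\nabla f|^2\,d\mu
$$
for every Lipschitz function $f$.
\end{thm}

Some lower bound on $N$ is necessary, since $\mu$ need not exist when $N\le\Gamma/2$.

Our second result concerns the two-component plasma. A function is called \emph{symmetric} if it is invariant under the permutations of particles of equal charge.

\begin{thm}\label{T2}
Let $0<\beta<2$ and $e\in\{-1,1\}^N$.
\begin{enumerate}
\item Let $M$ be the unit sphere of $\mathbb R^3$, and assume that $\sum_ie_i=0$. Then every symmetric Lipschitz function satisfies
\begin{equation}\label{gapS}
\Big(2-\frac\beta2\Big)\Var_\mu(f)\le\int|\nabla f|^2\,d\mu .
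\end{equation}
Equality holds for $f=\sum_ia\cdot z_i$, with $a\in\mathbb R^3$.
\item Let $\nu$ be the probability measure on $\mathbb C^N$ with density proportional to
$$\prod_{i<j}|w_i-w_j|^{\beta e_ie_j}\prod_ie^{-|w_i|^2/2}.$$
Then every symmetric Lipschitz function satisfies $\Var_\nu(f)\le\int|\nabla f|^2d\nu$. Equality holds for $f=\re\sum_iw_i$.
\end{enumerate}
\end{thm}

Thus the gap does not close as $\beta$ approaches the collapse threshold $2$, although the partition function diverges.

\subsection{What remains open}
We do not prove a uniform LSI at fixed $\beta$. In that regime we obtain only the Poincar\'e inequality, for symmetric observables and in the two geometries of Theorem~\ref{T2}. The constants of Theorem~\ref{T1} are not optimized, and negative temperatures are not treated.

\subsection{Related literature}
The stability of the two-component plasma for $\beta<2$ goes back to Deutsch and Lavaud \cite{DL} and Fr\"ohlich \cite{Fro}. Its large deviations were obtained by Lebl\'e, Serfaty and Zeitouni \cite{LSZ}. For signed vortices in the mean-field regime, large deviations and Gaussian fluctuations are studied in \cite{BG,GR}. Grotto and Romito \cite{GR} also prove uniform bounds on the partition function for unit charges.

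The uniform functional inequalities that we know of for singular interactions concern interactions of a single sign. In the mean-field regime, Rosenzweig \cite{Ros} proved a uniform LSI for the repulsive planar gas at every temperature. Guillin, Liu, Nectoux and Wu \cite{GLNW} proved uniform Poincar\'e, transport-information and log-Sobolev inequalities for repulsive gases on $\mathbb T^2$ and $\mathbb T^3$ at small charge. Boutiah, Kinzebulatov and Madou \cite{BKM} obtained a uniform spectral gap for attractive interactions. To our knowledge, Theorems~\ref{T1} and~\ref{T2} are the first results of this kind for point charges of both signs.

Step~2 of Proposition~\ref{defective} is the conditional entropy argument of \cite{Ros} and \cite[Section~3.3]{GLNW}. We apply it only after localization, because its one-particle hypothesis fails here. Lemma~\ref{BM} is the argument of Brezis and Merle \cite{BM}. Negative moments of the distances were controlled by Fisher information or by virial functionals, in other settings, in \cite{FHM,FJ}. The passage from a weak Poincar\'e inequality and a defective LSI to a spectral gap follows \cite{Aid,RW}.

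The derivation of Poincar\'e inequalities from $\bar\partial$-estimates is classical in K\"ahler geometry \cite{Fut}. For the Ginibre ensemble, Chafa\"i \cite{Cha} obtained the optimal Poincar\'e inequality on symmetric observables, using multiplication by the Vandermonde determinant and the holomorphic projection. Boursier and Lebl\'e \cite{BL} use the sign with which collisions enter the Levi matrix for $\beta\le2$, and prove exponential decay of correlations for the one-component plasma. Section~\ref{S3} extends this method to two species.

\subsection{Organization of the paper}
Section~\ref{S2} contains the proof of Theorem~\ref{T1}. We establish the virial inequality and localize (Sections~\ref{Svir} and~\ref{Sloc}), study one particle (Section~\ref{Sone}), and bound the exponential moments of the energy (Section~\ref{Sexp}). We then prove a defective LSI and remove its defect (Sections~\ref{Sdef} and~\ref{Sgap}). Section~\ref{S3}, which is independent of Section~\ref{S2}, contains the proof of Theorem~\ref{T2}. Two elementary lemmas are proved in the appendix.

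\section{Localization: the uniform log-Sobolev inequality}\label{S2}

In this section $\beta=\Gamma/N$ and $\EE=\EE_\mu$. All constants depend only on $M$ and $\Gamma$, and $C$ may change from line to line. We assume $N\ge N_0$, where $N_0$ will be increased finitely many times. From the start we require $\beta\le1/64$. Set
$$
\varepsilon=\frac1{4+2\Gamma},\qquad\Theta_0=\frac1{N^2}\sum_{i\ne j}r_{ij}^{-\varepsilon}.
$$

\subsection{A virial inequality}\label{Svir}

\begin{prop}\label{virial}
There is a constant $K_0$ such that every Lipschitz $f$ with $\mu(f^2)=1$ satisfies
$$
\mu(\Theta_0f^2)\le K_0\Big(1+\sqrt{\EE[f]/N}\Big).
$$
\end{prop}

\begin{proof}
We freeze $z_1=a$ and push the other particles away from $a$.

\textbf{Step 1. The vector field.} By translating and dilating the charts of a finite atlas, we find a conformal coordinate $w$ centered at $a$ whose range contains $\{|w|\le2\}$. On this disc, the logarithm of the conformal factor and the function $g+\log|w-w'|$ are bounded in $C^1$, uniformly in $a$.

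Fix $T\ge1$. Choose a smooth function $\psi$ on $\mathbb R$ which vanishes on $(-\infty,0]$, is eventually constant, and satisfies $0\le\psi'\le1$ and $\psi(t)\ge\min(t,T)-1$. Define
$$
k=\exp\big(\varepsilon\,\psi(-\log|w|)\big),\qquad\xi=(k-1)\,w,
$$
with $k=1$ and $\xi=0$ outside $\{|w|\le1\}$. Then $\xi$ is a smooth real vector field on $M$, with $\xi(a)=0$. Uniformly in $a$ and $T$,
\begin{equation}\label{div}
|\xi|\le C,\qquad\dv\xi\ge(2-\varepsilon)k-C .
\end{equation}

\textbf{Step 2. Its action on the kernel.} Let $J(z,z')=-\xi(z)\cdot\nabla_zg-\xi(z')\cdot\nabla_{z'}g$, and write $k=k(z)$, $k'=k(z')$. We claim that
\begin{equation}\label{J}
\big|J(z,z')-\min(k,k')\big|\le\varepsilon\min(k,k')+C .
\end{equation}
If one point lies outside $\{|w|\le2\}$, then $J$ is bounded and $\min(k,k')=1$, so \eqref{J} holds. Otherwise we may assume $|w'|\le|w|$, so that $k\le k'$. Then
$$
J=\re\frac{kw-k'w'}{w-w'}+O(1)=k-\re\frac{(k'-k)w'}{w-w'}+O(1).
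$$
The last fraction vanishes if $w'=0$ or $|w'|=|w|$. In the remaining case, put $t=|w|/|w'|>1$. Since $k'\le t^\varepsilon k$, its modulus is at most $k(t^\varepsilon-1)/(t-1)\le\varepsilon k$. This proves \eqref{J}.

\textbf{Step 3. Positivity.} Write $k_j=k(z_j)$. Whatever the signs of the charges,
$$
\sum_{i,j\ge2}e_ie_j\min(k_i,k_j)=\int_0^\infty\Big(\sum_{j\ge2}e_j\mathbf 1_{k_j>t}\Big)^2dt\ge0 .
$$
Hence the sum over $2\le i<j$ is at least $-\frac12\sum_{j\ge2}k_j$. We also have $\sum_{2\le i<j}\min(k_i,k_j)\le\frac N2\sum_{j\ge2}k_j$, and $|J(a,z_j)|\le2k_j+C$. By \eqref{div} and \eqref{J}, the function
$$D=\sum_{j\ge2}\dv\xi(z_j)+\beta\sum_{1\le i<j}e_ie_jJ(z_i,z_j)$$
satisfies
$$
D\ge\Big(2-\varepsilon-\frac{\varepsilon\Gamma}2-\frac{5\beta}2\Big)\sum_{j\ge2}k_j-CN\ge\sum_{j\ge2}k_j-CN,
$$
because $\varepsilon(1+\Gamma/2)=1/4$.

\textbf{Step 4. Conclusion.} Let $\mu^a$ be the conditional law of $(z_2,\dots,z_N)$ given $z_1=a$. By Lemma~\ref{ibp},
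$$
\mu^a(Df^2)=-2\int f\sum_{j\ge2}\xi(z_j)\cdot\nabla_jf\,d\mu^a\le C\sqrt N\,\mu^a(|f|\,|\nabla f|).
$$
As $T\to\infty$, we have $\liminf k(z)\ge c\,d(a,z)^{-\varepsilon}$ on $M$, for some $c>0$. We apply Fatou's lemma, integrate in $a$ and use the Cauchy--Schwarz inequality. This gives
$$
\int\sum_{j\ge2}r_{1j}^{-\varepsilon}f^2d\mu\le CN+C\sqrt{N\EE[f]} .
$$
The same bound holds with any index in place of $1$. Summing these $N$ bounds proves the proposition.
\end{proof}

\subsection{Spread configurations}\label{Sloc}
Enlarge $K_0$ so that $\iint d(z,z')^{-\varepsilon}\sigma(dz)\sigma(dz')\le K_0$, and put $K=2K_0$. Fix $\delta\in(0,1)$ such that $\Gamma(2K\delta^\varepsilon)^{1/2}\le1/64$. Define
$$
\Theta=\frac1{N^2}\sum_{i\ne j}\max(r_{ij},\delta)^{-\varepsilon}\le\Theta_0,\qquad\GG=\{\Theta\le2K\}.
$$
By Proposition~\ref{virial},
\begin{equation}\label{bad}
f=0\ \text{ on }\{\Theta<K\}\quad\Longrightarrow\quad N\mu(f^2)\le\EE[f].
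\end{equation}

Let $\vartheta$ be equal to $0$ on $[0,K]$, equal to $\pi/2$ on $[2K,\infty)$, and affine in between. Set $\chi_1=\cos\vartheta(\Theta)$ and $\chi_2=\sin\vartheta(\Theta)$. Since $|\nabla_i\Theta|\le C/N$ for every $i$,
\begin{equation}\label{ims}
|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\frac CN,\qquad\EE[\chi_1f]+\EE[\chi_2f]\le\EE[f]+\frac CN\,\mu(f^2).
\end{equation}
We also have
\begin{equation}\label{small}
\mu(\GG^c)\le CN^{-2},\qquad\bm(\Theta>K)\le CN^{-1}.
\end{equation}
The first bound is \eqref{bad} applied to $\chi_2$. The second follows from $\bm(\Theta)\le K/2$ and from $\Var_\bm(\Theta)\le C/N$, which is given by the Poincar\'e inequality for $\bm$.

A family of at most $N$ points is called \emph{spread} if every ball of radius $\delta/2$ contains at most $1/(32\beta)$ of them. A subfamily of a spread family is spread. Moreover, \emph{every configuration in $\GG$ is spread}. Indeed, if such a ball contains $n$ of its points, then $n(n-1)\delta^{-\varepsilon}\le2KN^2$, and so
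$$\beta n\le\beta+\Gamma(2K\delta^\varepsilon)^{1/2}\le1/32.$$

\subsection{Inequalities for one particle}\label{Sone}
Consider a family of at most $N$ poles $(z_j)$ and a potential
\begin{equation}\label{Phi}
\Phi=\beta\sum_ja_j\,g(\cdot,z_j),\qquad|a_j|\le1 .
\end{equation}

\subsubsection{Spread poles}

\begin{lem}\label{BM}
There is a constant $C_1$ such that $\int e^{32|\Phi|}d\sigma\le C_1$ whenever the poles are spread.
\end{lem}

\begin{proof}
Cover $M$ by finitely many balls $B(b,\delta/4)$. On one such ball, the poles outside $B(b,\delta/2)$ contribute at most $C$ to $|\Phi|$. The set $A$ of the other poles satisfies $32\beta|A|\le1$. By convexity,
$$
\exp\Big(32\beta\sum_{j\in A}|g(\cdot,z_j)|\Big)\le1+32\beta\sum_{j\in A}e^{|g(\cdot,z_j)|}.
$$
The right-hand side has bounded integral, because $e^{|g|}\le C/d$.
\end{proof}

\begin{prop}\label{onesite}
If the poles are spread, then $\pi=e^{-\Phi}\sigma/\sigma(e^{-\Phi})$ satisfies $\Ent_\pi(f^2)\le C\,\EE_\pi[f]$ for every Lipschitz function $f$ on $M$.
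\end{prop}

\begin{proof}
We use H\"older's inequality twice, together with the Sobolev inequality $\|f-\sigma(f)\|_6\le C\|\nabla f\|_{3/2}$:
$$
\Big(\int|f-\sigma(f)|^4e^{-\Phi}d\sigma\Big)^{1/2}\le C\|e^{-\Phi}\|_3^{1/2}\,\|\nabla f\|_{3/2}^2\le C\|e^{-\Phi}\|_3^{1/2}\,\|e^\Phi\|_3\int|\nabla f|^2e^{-\Phi}d\sigma .
$$
By Lemma~\ref{BM}, both norms are bounded, and $1\le\sigma(e^{-\Phi})\le C$. Hence $u=f-\pi(f)$ satisfies $\pi(u^4)^{1/2}\le C\EE_\pi[f]$. By Jensen's inequality,
$$
\Ent_\pi(u^2)\le\pi(u^2)\log\frac{\pi(u^4)}{\pi(u^2)^2}\le2\pi(u^4)^{1/2}.
$$
We conclude by \eqref{rothaus}.
\end{proof}

\subsubsection{Arbitrary poles}
For concentrated poles we use the following substitute. Its last term is the quantity controlled by the virial inequality.

\begin{prop}\label{crude}
Suppose that there are $N-1$ distinct poles. For a Lipschitz function $f\not\equiv0$ on $M$, let
$$
q=\frac{f^2e^{-\Phi}}{\sigma(f^2e^{-\Phi})},\qquad I=\frac{\sigma(|\nabla f|^2e^{-\Phi})}{\sigma(f^2e^{-\Phi})},\qquad r_j=d(\cdot,z_j).
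$$
Then
$$
\int q\log q\,d\sigma\le C\Big(1+I+\frac1N\sum_j\int r_j^{-\varepsilon}q\,d\sigma\Big).
$$
\end{prop}

\begin{proof}
\textbf{Step 1. A local length scale.} Fix $\rho_0\le1$ smaller than the injectivity radius. Choose $C_0=C_0(M)$ such that $|\nabla g|\le C_0/d$ and such that, for $s\le\rho_0/7$ and $0\le u\in W^{1,1}(M)$,
\begin{equation}\label{hardy}
\int_{B(b,s)}\frac u{d(\cdot,b)}\,d\sigma\le C_0\int_{B(b,2s)}\Big(|\nabla u|+\frac us\Big)d\sigma .
\end{equation}
Inequality \eqref{hardy} follows, with a cutoff, from the planar identity $\dv(x/|x|)=1/|x|$.

Let $\theta=\min(\Gamma/2,1/(2C_0^2))$ and $n=\lfloor\theta/\beta\rfloor$. For $N\ge N_0$, we have $2\le n\le N-1$ and $n\ge cN$. Let $\ell(z)$ be the minimum of $\rho_0$ and of the distance from $z$ to its $n$-th nearest pole. The function $\ell$ is positive and $1$-Lipschitz. The open ball $B(z,\ell(z))$ contains fewer than $n$ poles. If $\ell(z)<\rho_0$, the closed ball contains at least $n$ of them. Therefore
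\begin{equation}\label{ell}
\log\frac1\ell\le\log\frac1{\rho_0}+\frac1{\varepsilon n}\sum_jr_j^{-\varepsilon}.
\end{equation}

\textbf{Step 2. A gradient bound.} Let $u=q\ell$. Near a pole, $e^{-\Phi}|\nabla\Phi|=O(r_j^{-1-\beta})$, so $u\in W^{1,1}(M)$. We have
$$
|\nabla u|\le q+|\nabla q+q\nabla\Phi|+C_0\beta\sum_j\frac u{r_j},\qquad\int|\nabla q+q\nabla\Phi|\,d\sigma\le2\sqrt I .
$$
At a given point $z$, the terms with $r_j\ge\ell/8$ contribute at most $8C_0\Gamma q$.

For the other terms, put $s_j=\ell(z_j)/7$. If $r_j(z)<\ell(z)/8$, then $z\in B(z_j,s_j)$. On $B(z_j,2s_j)$ we have $5s_j\le\ell\le9s_j$. Hence $u/s_j\le9q$ and $r_j<\ell$ on this ball. The latter inequality shows that each point belongs to fewer than $n$ of the balls $B(z_j,2s_j)$. By \eqref{hardy}, the integral of these terms is at most
$$
C_0^2\beta n\int(|\nabla u|+9q)\,d\sigma\le\frac12\|\nabla u\|_1+\frac92 .
$$
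After absorbing the gradient term, we obtain $\|\nabla u\|_1\le C(1+\sqrt I)$.

\textbf{Step 3. Conclusion.} The embedding $W^{1,1}(M)\subset L^2(M)$ gives $\|u\|_2^2\le C(1+I)$. By Jensen's inequality,
$$
\int q\log q\,d\sigma\le\log\int q^2\ell^2d\sigma+2\int q\log\frac1\ell\,d\sigma .
$$
The result follows from \eqref{ell}.
\end{proof}

\subsection{Exponential moments of the energy}\label{Sexp}
Let $(P_\tau)$ be the heat semigroup of $M$. We write $g=g_\tau+h$, where $g_\tau=P_\tau g$. Both kernels are symmetric and have mean zero in each variable. The kernel $g_\tau$ is smooth and of positive type. Set
$$
L=\frac\beta2\sum_{i,j}e_ie_j\,g_\tau(z_i,z_j)\ge0,\qquad W=\beta\sum_{i<j}e_ie_j\,h(z_i,z_j).
$$
Then $|U-L-W|\le\frac\Gamma2\sup|g_\tau|$.

\begin{prop}\label{moments}
One can fix $\tau=\tau(M,\Gamma)>0$ so that $\int_\GG e^{4|W|}d\bm\le C$. Consequently, for every $R>0$,
\begin{equation}\label{exp}
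\int_\GG e^{-4U}d\bm\le C,\qquad\int_{\GG\cap\{L\le2R\}}e^Ud\bm\le Ce^{2R},\qquad1\le Z\le C .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Decoupling.} Let $A$ be a uniformly random subset of $\{1,\dots,N\}$. Each pair is separated by $A$ with probability $1/2$, so
$$
4W=\mathbb E_A\sum_{i\in A}e_i\Psi(z_i),\qquad\Psi=8\beta\sum_{j\notin A}e_jh(\cdot,z_j).
$$
By Jensen's inequality, it suffices to bound $\int_\GG\exp(\pm\sum_{i\in A}e_i\Psi(z_i))\,d\bm$ for each fixed $A$. We enlarge $\GG$ to the set on which $(z_j)_{j\notin A}$ is spread.

We have $\Psi=8(\Phi-P_\tau\Phi)$, with $\Phi$ of the form \eqref{Phi}. By the inequalities of Cauchy--Schwarz and Jensen and by Lemma~\ref{BM}, $\int e^{2|\Psi|}d\sigma\le C_1$. This constant does not depend on $\tau$. Since $\sigma(\Psi)=0$,
$$
\int e^{\pm e_i\Psi}d\sigma\le1+\frac12\int\Psi^2e^{|\Psi|}d\sigma\le\exp\big(\sqrt{C_1}\,\|\Psi\|_4^2\big).
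$$
We integrate the variables $z_i$, $i\in A$. It remains to bound $\mathbb E\exp(\sqrt{C_1}NX^2)$, where $X=\|\Psi\|_4$ and the points $z_j$, $j\notin A$, are independent with law $\sigma$.

\textbf{Step 2. Concentration.} Let $\kappa=\sup_z\|h(\cdot,z)\|_4$. The family $\{g(\cdot,z)\}$ is compact in $L^4(\sigma)$, so $\kappa\to0$ as $\tau\to0$.

For each $z$, $\Psi(z)$ is a sum of independent centered variables. Hence $\mathbb EX^4\le3N^2(8\beta\kappa)^4$, and $\mathbb EX\le16\beta\kappa\sqrt N$. Moving one point changes $X$ by at most $16\beta\kappa$. The bounded differences inequality \cite{McD} gives, for $t\ge0$,
$$
\mathbb P\big(NX^2>256\,\Gamma^2\kappa^2(1+t)^2\big)\le e^{-2t^2}.
$$
Fix $\tau$ so that $256\sqrt{C_1}\,\Gamma^2\kappa^2\le1/2$. Then $\mathbb P(\sqrt{C_1}NX^2>1+t^2)\le e^{-2t^2}$, which gives the required bound.

\textbf{Step 3. Proof of \eqref{exp}.} The first two bounds follow from $L\ge0$ and $|U-L-W|\le C$. For $N\ge N_0$, \eqref{small} gives $\mu(\GG)\ge1/2$. Therefore $Z\le2\int_\GG e^{-U}d\bm\le C$.
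\end{proof}

We record two more properties of $L$:
\begin{equation}\label{L}
\bm(L)\le C,\qquad|\nabla L|^2\le CL .
\end{equation}
In $\bm(L)$, only the diagonal terms contribute. For the gradient bound, the eigenfunction expansion gives $g_\tau(z,z')=\langle\phi(z),\phi(z')\rangle$, where $\phi$ is a smooth map into a Hilbert space. Then $L=\frac\beta2|Y|^2$ with $Y=\sum_ie_i\phi(z_i)$, and $|\nabla L|^2\le CN\beta^2|Y|^2$.

\subsection{A log-Sobolev inequality with bounded defect}\label{Sdef}

\begin{prop}\label{defective}
Every Lipschitz function $f$ on $M^N$ satisfies $\Ent_\mu(f^2)\le C\EE[f]+C\mu(f^2)$.
\end{prop}

\begin{proof}
In Steps 1 and 2, we assume $\mu(f^2)=1$ and set $Q=f^2\mu$. Since $2\beta<2$, Lemma~\ref{finite} shows that the density of $Q$ belongs to $L^2(\bm)$. All the quantities below are therefore finite, and
\begin{equation}\label{split}
H(Q|\mu)=H(Q|\bm)+Q(U)+\log Z .
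\end{equation}

\textbf{Step 1. Concentrated configurations.} We apply Proposition~\ref{crude} to each term of \eqref{han}. The $Q$-averages of the $N$ quantities $I$ have sum at most $\EE[f]$. Thus
$$
H(Q|\bm)\le C\big(N+\EE[f]+NQ(\Theta_0)\big).
$$
Since $|g|\le Cd^{-\varepsilon}$, we also have $Q(U)\le CNQ(\Theta_0)$. By \eqref{split}, \eqref{exp} and Proposition~\ref{virial}, $H(Q|\mu)\le C(N+\EE[f])$. If $f$ vanishes on $\{\Theta<K\}$, then \eqref{bad} absorbs the term $N$, and
\begin{equation}\label{LSbad}
H(Q|\mu)\le C\EE[f].
\end{equation}

\textbf{Step 2. Spread configurations.} Suppose now that $f$ vanishes outside $\GG$. Let
$$
S=\sum_i\int H(Q_i|\mu_i)\,dQ=\sum_i\int\Ent_{\mu_i}(f^2)\,d\mu .
$$
If $f$ is not identically zero as a function of $z_i$, then the other points form a spread family. So Proposition~\ref{onesite} gives $S\le C\EE[f]$.

Since $\sigma(e^{-\Phi_i})\ge1$, we have $H(Q_i|\mu_i)\ge H(Q_i|\sigma)+Q_i(\Phi_i)$. Moreover $\sum_i\Phi_i(z_i)=2U$. By \eqref{han},
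$$
S\ge H(Q|\bm)+2Q(U).
$$
As $Q$ is carried by $\GG$, the variational formula for the entropy and \eqref{exp} give
$$
-4Q(U)\le H(Q|\bm)+\log\int_\GG e^{-4U}d\bm\le H(Q|\bm)+C .
$$
Hence $\frac12H(Q|\bm)\le S+C$. Returning to \eqref{split},
\begin{equation}\label{LSgood}
H(Q|\mu)\le\tfrac12S+\tfrac12H(Q|\bm)+C\le\tfrac32S+C\le C\EE[f]+C .
\end{equation}

\textbf{Step 3. Gluing.} The functional $\Ent_\mu$ is convex and homogeneous of degree one. So, for any $f$,
$$
\Ent_\mu(f^2)\le\Ent_\mu(\chi_1^2f^2)+\Ent_\mu(\chi_2^2f^2).
$$
We apply \eqref{LSgood} to $\chi_1f$ and \eqref{LSbad} to $\chi_2f$, after normalization, and conclude by \eqref{ims}.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}\label{Sgap}
It remains to prove a uniform Poincar\'e inequality. We first compare $\mu$ with $\bm$ on bounded functions.

\begin{lem}\label{weak}
For every $R\ge1$ and every Lipschitz function $u:M^N\to[0,1]$,
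$$
\Var_\mu(u)^2\le C\Big(e^R\sqrt{\EE[u]}+R^{-1/2}+N^{-1/2}\Big).
$$
\end{lem}

\begin{proof}
Put $s=R^{-1/2}+N^{-1/2}$ and $\zeta=\chi_1\min\{1,(2-L/R)_+\}$. This function vanishes outside $\GG\cap\{L\le2R\}$. By \eqref{ims}, \eqref{small} and \eqref{L}, we have $|\nabla\zeta|\le Cs$ and $\bm(\zeta\ne1)\le Cs$.

Apply \eqref{cheeger} to $\zeta u$, and let $b=\bm(\zeta u)\in[0,1]$. Using the Cauchy--Schwarz inequality and \eqref{exp}, we get
$$
\int|u-b|\,d\bm\le Cs+C\int\zeta|\nabla u|\,d\bm\le Cs+C\Big(Z\,\EE[u]\int\zeta^2e^Ud\bm\Big)^{1/2}\le Cs+Ce^R\sqrt{\EE[u]} .
$$
On the other hand, since $|u-b|\le1$ and $Z\ge1$,
$$
\Var_\mu(u)\le\mu(\GG^c)+\Big(\int_\GG e^{-2U}d\bm\Big)^{1/2}\Big(\int|u-b|\,d\bm\Big)^{1/2}.
$$
The lemma follows from \eqref{small} and \eqref{exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $f\ge0$ be Lipschitz, with $\mu(f^2)=1$ and $\mu(f=0)\ge1/2$. We show that $\EE[f]\ge c$ for some constant $c>0$. We may assume $\EE[f]\le1$.

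By Proposition~\ref{defective}, $\mu(f^2\log_+f^2)\le C$. So there is a constant $T\ge1$ such that $\mu(f^2\mathbf 1_{f>T})\le1/2$. The function $u=\min(f/T,1)$ vanishes on a set of measure at least $1/2$. Hence
$$
\Var_\mu(u)\ge\tfrac12\mu(u^2)\ge\frac1{4T^2}.
$$
Choose $R$ and $N_0$ so that the last two terms in Lemma~\ref{weak} contribute at most $1/(32T^4)$. The lemma then gives $\EE[f]\ge\EE[u]\ge c$.

For a general Lipschitz $f$ with median $b$, we apply this bound to $(f-b)_+$ and $(f-b)_-$, after normalization, and add the two inequalities. We obtain $c\Var_\mu(f)\le\EE[f]$. Finally, \eqref{rothaus} and Proposition~\ref{defective}, applied to $f-\mu(f)$, give
$$
\Ent_\mu(f^2)\le C\EE[f]+(C+2)\Var_\mu(f)\le2C_{\rm LS}\,\EE[f].\qedhere
$$
\end{proof}

\subsection{Consequences}

\begin{cor}
Let $Q_t$ be the law of the Langevin dynamics at time $t$. For $N$ large enough, depending only on $M$ and $\Gamma$,
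$$
H(Q_t|\mu)\le e^{-2t/C_{\rm LS}}H(Q_0|\mu),\qquad H(Q_t|\bm)\le2e^{-2t/C_{\rm LS}}H(Q_0|\mu)+C .
$$
\end{cor}

\begin{proof}
The first bound is the usual consequence of the LSI. For the second, \eqref{split} and the variational formula for the entropy give $H(Q|\bm)\le2H(Q|\mu)+\log\int e^{-2U}d\bm$. The last integral is the partition function with parameter $2\Gamma$, which is bounded by \eqref{exp}.
\end{proof}

In particular, if $H(Q_0|\mu)=O(N)$, then after a time of order $\log N$ the entropy per particle relative to independent uniform points is $O(1/N)$.

\section{Plurisubharmonicity: the exact spectral gap at fixed temperature}\label{S3}

In this section $0<\beta<2$ and $e_i=\pm1$. We denote by $\lambda$ the Lebesgue measure on $\mathbb C^N$, and we write $\bar\partial_i=\partial/\partial\bar w_i$.

\subsection{Approximation by holomorphic functions}
We use H\"ormander's theorem in the following form \cite{Hor,Dem}. Let $\varphi$ be plurisubharmonic on $\mathbb C^N$. Assume that its Levi matrix dominates ${\rm diag}(c_1,\dots,c_N)$ in the sense of distributions, where the $c_i$ are positive continuous functions. Then, for every $\bar\partial$-closed form $v=\sum_iv_i\,d\bar w_i$, there is $u$ such that $\bar\partial u=v$ and
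\begin{equation}\label{hormander}
\int|u|^2e^{-\varphi}d\lambda\le\int\sum_i\frac{|v_i|^2}{c_i}\,e^{-\varphi}d\lambda,
\end{equation}
provided that the right-hand side is finite.

\begin{lem}\label{hol}
Let $V$ be smooth on $\mathbb C$, with $V_{w\bar w}>0$. Let $\nu$ be a probability measure with density proportional to
$$\prod_{i<j}|w_i-w_j|^{\beta e_ie_j}\prod_ie^{-V(w_i)}.$$
Then the space $\mathcal H$ of symmetric entire functions in $L^2(\nu)$ is closed. Every symmetric locally Lipschitz function $f\in L^2(\nu)$ satisfies
$$
\min_{F\in\mathcal H}\int|f-F|^2d\nu\le\int\sum_i\frac{|\bar\partial_if|^2}{V_{w\bar w}(w_i)}\,d\nu .
$$
\end{lem}

\begin{proof}
Consider the polynomials
$$
P=\prod_{i<j,\ e_i=e_j}(w_i-w_j),\qquad\widetilde P=\prod_{i<j,\ e_i\ne e_j}(w_i-w_j).
$$
The density of $\nu$ is proportional to $|P|^2e^{-\varphi}$, where
$$
\varphi=(2-\beta)\log|P|+\beta\log|\widetilde P|+\sum_iV(w_i).
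$$
Since $0<\beta<2$, the first two terms are plurisubharmonic. So \eqref{hormander} applies with $c_i=V_{w\bar w}(w_i)$.

Call a function \emph{alternating} if it changes sign under every transposition of two equal charges. An alternating entire function vanishes on the corresponding hyperplanes, so it is the product of $P$ and a symmetric entire function. Thus multiplication by $P$ identifies $\mathcal H$ with the alternating entire functions in $L^2(e^{-\varphi}\lambda)$. This space is closed, because $e^{-\varphi}$ is locally bounded from below.

We may assume that the right-hand side in the statement is finite. Solve $\bar\partial u=\bar\partial(Pf)=P\bar\partial f$ with the bound \eqref{hormander}. The projection on alternating functions is orthogonal in $L^2(e^{-\varphi}\lambda)$, fixes $Pf$, and preserves entire functions. We may therefore replace $u$ by its projection. Then $Pf-u$ is entire and alternating, so it equals $PF$ with $F\in\mathcal H$. Since $u=P(f-F)$, the bound \eqref{hormander} is the claimed inequality.
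\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

\begin{proof}[Proof of Theorem~\ref{T2}(1)]
\textbf{Step 1. Stereographic projection.} On the unit sphere, $g(z,z')=-\log|z-z'|$ up to an additive constant. In a stereographic coordinate,
$$
|z-z'|^2=\frac{4|w-w'|^2}{(1+|w|^2)(1+|w'|^2)},
$$
and $\sigma$ has density proportional to $(1+|w|^2)^{-2}$. By neutrality, $e_i\sum_{j\ne i}e_j=-1$. Hence $\mu$ is the measure of Lemma~\ref{hol} with
$$
V(w)=\Big(2-\frac\beta2\Big)\log(1+|w|^2),\qquad V_{w\bar w}=\frac{2-\beta/2}{(1+|w|^2)^2}.
$$
For real $f$, the spherical gradient satisfies $|\nabla_if|^2=(1+|w_i|^2)^2|\bar\partial_if|^2$. The lemma gives
$$
\Big(2-\frac\beta2\Big)\min_{F\in\mathcal H}\int|f-F|^2d\mu\le\int|\nabla f|^2d\mu .
$$

\textbf{Step 2. The space $\mathcal H$ consists of the constants.} Fix all the variables except $w_i$. As $w_i\to\infty$, the density is comparable to $|w_i|^{-\beta}|w_i|^{-4+\beta}=|w_i|^{-4}$. An entire function of one variable which is square integrable near infinity against this weight is constant, as its Taylor expansion shows. By Fubini's theorem, every $F\in\mathcal H$ satisfies $\partial F/\partial w_i=0$ almost everywhere, hence everywhere. This proves \eqref{gapS}.

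\textbf{Step 3. Equality.} Let $f=\sum_ia\cdot z_i$. Then $\nabla_if=\xi(z_i)$, where $\xi(z)=a-(a\cdot z)z$. We have
$$
\dv\xi=-2\,a\cdot z,\qquad\frac{(z-z')\cdot(\xi(z)-\xi(z'))}{|z-z'|^2}=-\frac{a\cdot z+a\cdot z'}2 .
$$
The function $D$ of Lemma~\ref{ibp} is therefore
$$
D=-2f-\frac\beta2\sum_i(a\cdot z_i)\,e_i\sum_{j\ne i}e_j=-\Big(2-\frac\beta2\Big)f .
$$
Applying that lemma to the functions $1$ and $f$ gives $\mu(f)=0$ and $\EE_\mu[f]=(2-\beta/2)\mu(f^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}(2)]
Here $V_{w\bar w}=1/2$. Let $f$ be real and symmetric, with $\nu(f)=0$, and let $F$ be its orthogonal projection on $\mathcal H$. Since $|\bar\partial_if|^2=|\nabla_if|^2/4$, Lemma~\ref{hol} gives $\nu(|f-F|^2)\le\frac12\EE_\nu[f]$.

The measure $\nu$ is invariant under $w\mapsto e^{it}w$. Averaging over $t$ gives $\nu(F)=F(0)$ and $\nu(F^2)=F(0)^2$. As $\mathcal H$ contains the constants, $\nu(F)=\nu(f)=0$. So $F$ and $\bar F$ are orthogonal. Since $f$ is real, its inner product with each of them equals $\nu(|F|^2)$. Bessel's inequality yields $2\nu(|F|^2)\le\nu(f^2)$, and hence
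$$
\nu(f^2)\le2\,\nu(|f-F|^2)\le\EE_\nu[f].
$$
Finally, the interaction is translation invariant. So $\re\sum_iw_i$ is Gaussian with variance $N$, which equals its Dirichlet energy.
\end{proof}

\subsection{Consequences}
On the sphere, each particle has law $\sigma$, by rotation invariance. Applying \eqref{gapS} to a linear statistic gives the following bound on the fluctuations of the total density.

\begin{cor}
For the neutral two-component plasma on the unit sphere with $0<\beta<2$, every Lipschitz function $\phi$ satisfies
$$
\Var_\mu\Big(\sum_{i=1}^N\phi(z_i)\Big)\le\frac N{2-\beta/2}\int|\nabla\phi|^2d\sigma,
$$
with equality for the spherical harmonics of degree one.
\end{cor}

\section{Appendix}

\subsection{Finiteness of the partition function}
The following fact is classical for neutral systems of unit charges \cite{DL,Fro}.

\begin{lem}\label{finite}
If $0<\beta<2$ and $e\in[-1,1]^N$, then $Z<\infty$. The integral of $e^{-U}$ is also finite when one of the points is fixed.
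\end{lem}

\begin{proof}
The energy is affine in each $e_i$. So $e^{-U}$ is bounded pointwise by its maximum over $e\in\{-1,1\}^N$, and it suffices to treat unit charges. In that case $e^{-U}\le C_N\prod_{i<j}r_{ij}^{\beta e_ie_j}$.

Choose a closest pair $(x,y)$ of opposite charges. Any other point $x'$ with the sign of $x$ satisfies
$$d(x',x)\le d(x',y)+d(x,y)\le2d(x',y),$$
and the same holds with the roles of the signs exchanged. So all the factors involving $x$ or $y$ have product at most $C_Nd(x,y)^{-\beta}$. Remove this pair and repeat. When no opposite pair remains, the remaining product is bounded.

Thus $e^{-U}$ is at most a constant times a finite sum of products of factors $r_{ij}^{-\beta}$ over disjoint pairs. Each such product is integrable, also when one point is fixed.
\end{proof}

In the plane, the remaining product grows at most polynomially. The measure of Theorem~\ref{T2}(2) is therefore well defined as well.

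\subsection{Integration by parts}

\begin{lem}\label{ibp}
Let $\xi$ be a smooth vector field on $M$, and set
$$X=\sum_j\xi(z_j)\cdot\nabla_j,\qquad D=\sum_j\dv\xi(z_j)-XU.$$
Then $D$ is bounded, and $\mu(Xf)=-\mu(Df)$ for every Lipschitz $f$. If $\xi(a)=0$, the same holds for the conditional law given $z_1=a$, with both sums restricted to $j\ge2$.
\end{lem}

\begin{proof}
In a conformal chart, the derivative of $\log|w-w'|$ along $X$ is $\re\frac{\xi(w)-\xi(w')}{w-w'}$, which is bounded. So $XU$ and $D$ are bounded.

The flow $(\Xi_t)$ of $X$ applies the same diffeomorphism to all the points. It therefore preserves the set of configurations without collisions. A change of variables on this set gives
$$
\mu(f)=\int f\circ\Xi_t\,\exp\Big(\int_0^tD\circ\Xi_s\,ds\Big)d\mu .
$$
We differentiate at $t=0$, using dominated convergence. If $\xi(a)=0$, the flow fixes $a$, and the same argument applies to the conditional law.
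\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aid} S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, \emph{J. Funct. Anal.} 158 (1998).

\bibitem{BH} S. G. Bobkov and C. Houdr\'e, Isoperimetric constants for product probability measures, \emph{Ann. Probab.} 25 (1997).

\bibitem{BG} T. Bodineau and A. Guionnet, About the stationary states of vortex systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).

\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{BKM} S. E. Boutiah, D. Kinzebulatov and K. R. Madou, Uniform many-particle spectral gap inequality and heat kernel bounds for strong attractive interactions, arXiv:2609.17333.

\bibitem{BM} H. Brezis and F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, \emph{Comm. Partial Differential Equations} 16 (1991).

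\bibitem{Cha} D. Chafa\"i, preprint on the optimal Poincar\'e inequality for the complex Ginibre log-gas, 2026 (cited from memory).

\bibitem{Dem} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).

\bibitem{DL} C. Deutsch and M. Lavaud, Equilibrium properties of a two-dimensional Coulomb gas, \emph{Phys. Rev. A} 9 (1974).

\bibitem{FHM} N. Fournier, M. Hauray and S. Mischler, Propagation of chaos for the 2D viscous vortex model, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{FJ} N. Fournier and B. Jourdain, Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes, \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem{Fro} J. Fr\"ohlich, Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems, \emph{Comm. Math. Phys.} 47 (1976).

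\bibitem{Fut} A. Futaki, \emph{K\"ahler--Einstein Metrics and Integral Invariants}, Lecture Notes in Math. 1314, Springer, 1988.

\bibitem{GR} F. Grotto and M. Romito, A central limit theorem for Gibbsian invariant measures of 2D Euler equations, \emph{Comm. Math. Phys.} 376 (2020).

\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu, From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus, arXiv:2610.35350.

\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} 113 (1965).

\bibitem{LSZ} T. Lebl\'e, S. Serfaty and O. Zeitouni, Large deviations for the two-dimensional two-component plasma, \emph{Comm. Math. Phys.} 350 (2017).

\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989.

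\bibitem{RW} M. R\"ockner and F.-Y. Wang, Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups, \emph{J. Funct. Anal.} 185 (2001).

\bibitem{Ros} M. Rosenzweig, two preprints on the uniform log-Sobolev inequality for the two-dimensional Coulomb gas, as described in \cite[Section~1.6]{GLNW}.

\bibitem{Rot} O. S. Rothaus, Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities, \emph{J. Funct. Anal.} 64 (1985).

\end{thebibliography}

\end{document}
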